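\documentclass[journal,draftclsnofoot,onecolumn]{IEEEtran}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[noadjust]{cite}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eqdef}{\triangleq}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ind}{ind}

\title{Every Set of $t$ Integers Tiles a Grid of Dimension $O(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Gruslys, Leader, and Tan showed that every finite set of integers tiles $\Z^d$ by isometric copies for some $d$, and conjectured that $d$ can be bounded in terms of the size of the set alone. We prove this conjecture with a bound that is optimal up to a constant factor: every set of $t$ integers tiles $\Z^d$ periodically with $d=O(t)$. More generally, every set of $t$ points in $\Z^n$ tiles a grid of dimension $n+O(t\min\{n,t\})$. The construction starts from approximate tilings that are prescribed by cyclotomic classes in a finite field and analyzed with the Weil bound. Their errors are then removed with the help of auxiliary coordinates.
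\end{abstract}

\section{Introduction}
\IEEEPARstart{A}{finite} set that does not tile the grid in which it lies may still tile a grid of higher dimension, where its copies can point in several directions. A finite non-empty set $T\subset\Z^n$ is called a \emph{tile}, and it \emph{tiles} $\Z^d$, $d\geq n$, if $\Z^d$ can be partitioned into isometric copies of $T$. For example, $\{0,1,3,4\}$ does not tile $\Z$, but it tiles $\Z^2$.

Confirming a conjecture of Chalcraft, Gruslys, Leader, and Tan~\cite{GLT} proved that every tile tiles some $\Z^d$. For a tile inside a cube of side $k$ in $\Z^n$, their proof gives $d=\exp(O((n\log k)^2))$. Gruslys, Leader, and Tomon~\cite{GLTomon} turned the method into a general theorem on partitions of Cartesian powers, in which the exponent depends on the ground set. Bounds that do not depend on the diameter have been found for special shapes. Metrebian~\cite{Met} showed that an interval with its middle point removed tiles $\Z^4$, and Cambie~\cite{Cam} improved this to $\Z^3$.

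This paper concerns the dependence of the dimension on the number of points of the tile. Define
\[
D(t)\eqdef\min\{d \mid \text{every tile $T\subset\Z$ with $|T|\leq t$ tiles $\Z^d$}\},
\]
with $D(t)=\infty$ if there is no such $d$. In the concluding section of~\cite{GLT} it is conjectured that $D(t)$ is finite for every $t$, and it is suggested that for $T\subset\Z^n$ the dimension should be bounded in terms of $|T|$ and $n$. An example given there shows that $D(t)$ is unbounded. As far as we know, the conjecture has remained open.

One step of our proof resembles a construction from coding theory. Wei and Schwartz~\cite{WS}, building on Abdel-Ghaffar et al.~\cite{AMOT}, obtained tilings of $\Z^n$ by burst-error balls in which a single element $\alpha$ of a finite field determines the whole configuration. The geometric requirement becomes a condition on the cyclotomic classes of the values of certain polynomials at $\alpha$, and the Weil bound shows that the condition can be met (see~\cite{YCFG} for later developments). We also use cyclotomic classes, to decide which translates of $T$ are laid along each axis. In our setting the condition depends on the point that is to be covered, and each point is served by a constant fraction of the elements $\alpha$. We therefore let $\alpha$ vary with some auxiliary coordinates, and use those coordinates to repair the points that were not served.

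We obtain the following results:
\begin{enumerate}
\item We prove the conjecture of Gruslys, Leader, and Tan, and determine the order of growth, $D(t)=\Theta(t)$ (Theorem~\ref{th:order}).
\item We show that every tile $T\subset\Z^n$ with $t$ points tiles $\Z^d$ for some $d\leq n+Ct\min\{n,t\}$, where $C$ is an absolute constant (Theorem~\ref{th:grid}). The tiling is periodic, and uses only translations and permutations of the coordinates.
\item We derive both results from a tiling theorem for powers of an arbitrary finite Abelian group (Theorem~\ref{th:group}).
\end{enumerate}
Table~\ref{tab:summary} compares these bounds with the earlier ones.

Section~\ref{sec:prelim} reduces the problem to a finite group and introduces signed tilings and defects. Section~\ref{sec:comb} shows how two defects with disjoint supports can shorten a signed tiling, or convert it into a true tiling. Section~\ref{sec:field} constructs such defects from finite fields, and Section~\ref{sec:main} deduces the main theorems. Section~\ref{sec:disc} closes with some open problems.

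\section{Preliminaries}\label{sec:prelim}

We write $[a,b]$ for the set of integers from $a$ to $b$, $\Z_N$ for the integers modulo $N$, $\F_q$ for the field with $q$ elements, and $\One_A$ for the indicator function of a set $A$. All constants implied by $O(\cdot)$ are absolute.

Let $\Gamma$ be an Abelian group and let $T\subseteq\Gamma$ be finite and non-empty. For $a\in\Gamma$, let $a^{(i)}\in\Gamma^k$ be the vector with $a$ in coordinate $i$ and $0$ elsewhere, and let $T^{(i)}\eqdef\{a^{(i)}\mid a\in T\}$. An \emph{axis copy} of $T$ is a set $x+T^{(i)}$ with $x\in\Gamma^k$ and $i\in[1,k]$. A subset of $\Gamma^k$ is \emph{tileable} (by $T$) if it is a disjoint union of axis copies of $T$. In particular, the empty set is tileable.

\subsection{Group Splitting}

In the terminology of~\cite{BE,WS}, a set $T\subset\Z^n$ \emph{splits} a finite Abelian group $G$ if some homomorphism $\Z^n\to G$ is injective on $T$. Splittings are the standard way of lifting tilings from finite groups~\cite{SS}, and we need the following version.

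\begin{lemma}\label{lem:lift}
Let $\phi:\Gamma\to G$ be a homomorphism of Abelian groups which is injective on $T\subseteq\Gamma$. If $G^d$ is tileable by $\phi(T)$, then $\Gamma^d$ is tileable by $T$, with a tiling that is invariant under $(\ker\phi)^d$.
\end{lemma}

\begin{IEEEproof}
List the copies in the given tiling, each once, as $x+\phi(T)^{(i)}$ with $i\in[1,d]$ and $x\in X_i\subseteq G^d$. Apply $\phi$ coordinatewise, and take all the copies $v+T^{(i)}$ with $\phi(v)\in X_i$. The number of these that contain a point $p$ equals the number of pairs $(i,a)\in[1,d]\times T$ with $\phi(p)-\phi(a)^{(i)}\in X_i$. Since $\phi$ is injective on $T$, this number is $1$.
\end{IEEEproof}

\begin{definition}
A subset $T$ of a finite Abelian group $G$, with $|T|=t\geq2$, is \emph{admissible} if there is a function $u:G\to[0,t-1]$ such that
\begin{equation}\label{eq:adm}
\sum_{a\in T}u(x-a)\equiv1\pmod t\qquad\text{for all $x\in G$.}
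\end{equation}
\end{definition}

Covers with multiplicity $1$ modulo $t$ are central to~\cite{GLT,GLTomon}, and the next lemma is essentially from~\cite{GLT}.

\begin{lemma}\label{lem:adm}
For every tile $T\subset\Z^n$ with $|T|=t\geq2$, there are an integer $N\geq1$ and a homomorphism $\phi:\Z^n\to\Z_N$, injective on $T$, such that $\phi(T)$ is admissible.
\end{lemma}

\begin{IEEEproof}
For a large integer $B$, the map $x\mapsto\sum_iB^{i-1}x_i$ is injective on $T$, so we may assume that $n=1$. After a translation, $\min T=0$ and $\max T=w\geq1$. Regard~\eqref{eq:adm} as a recurrence for $u:\Z\to\Z_t$. Both $u(x)$ and $u(x-w)$ appear with coefficient $1$, so the transition
\[
(u(x-w),\dots,u(x-1))\mapsto(u(x-w+1),\dots,u(x))
\]
is a permutation of $\Z_t^w$. Any cycle of this permutation gives a periodic solution. Let $N>w$ be a multiple of its period, and let $\phi$ be reduction modulo $N$.
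\end{IEEEproof}

\subsection{Signed Tilings and Defects}

From here through Theorem~\ref{th:group}, we fix a finite Abelian group $G$ and an admissible set $T\subseteq G$ of size $t\geq2$.

\begin{definition}
The \emph{length} $\len(f)$ of a function $f:G^k\to\Z$ is the least $L$ for which
\[
f=\sum_{j=1}^{L}(\One_{A_j}-\One_{B_j})
\]
with tileable sets $A_j,B_j\subseteq G^k$. Such an expression for the constant function $1$ is a \emph{signed tiling}. We let $\delta(M)$ be the least $k\geq1$ for which the constant function $1$ on $G^k$ has length at most $M$. In both definitions, the minimum of the empty set is $\infty$.
\end{definition}

Clearly $\len(-f)=\len(f)$ and $\len(f+f')\leq\len(f)+\len(f')$, and $\delta$ is non-increasing. The sets $A_j$ of a signed tiling cover the whole space. Hence, if $\delta(M)$ is finite, $G^{\delta(M)}$ is a union of $M$ tileable sets.

\begin{lemma}\label{lem:basic}
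Let $X,Y,X_1,\dots,X_\nu$ be powers of $G$.
\begin{enumerate}
\item[(a)] If $A\subseteq X\times Y$ and the section $\{x\mid(x,y)\in A\}$ is tileable for every $y$, then $A$ is tileable. If $f:X\times Y\to\Z$ and $\len(f(\cdot,y))\leq L$ for every $y$, then $\len(f)\leq L$. The same holds for any division of the coordinates into two sets.
\item[(b)] For each $i\in[1,\nu]$, let $A_i\subseteq U_i\subseteq X_i$ be sets that may depend on $(x_1,\dots,x_{i-1})$, with $A_i$ always tileable. Then the following subset of $X_1\times\dots\times X_\nu$ is tileable:
\[
\bigcup_{i=1}^{\nu}\{x\mid x_i\in A_i\text{ and }x_l\notin U_l\text{ for all }l<i\}.
\]
In particular, taking $U_i=A_i$, the set of all $x$ with $x_i\in A_i$ for some $i$ is tileable.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
For (a), tile each section separately. For a function $f$, write each $f(\cdot,y)$ with exactly $L$ terms, adding empty sets if needed, and assemble the $j$th positive sets, and the $j$th negative sets, over all $y$. In (b), the $\nu$ sets in the union are pairwise disjoint. When all the blocks other than $x_i$ are fixed, the section of the $i$th set is $A_i$ or is empty, so (a) applies.
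\end{IEEEproof}

We describe an approximate tiling by the error it leaves.

\begin{definition}
A function $z:G^k\to\{-1,0,1\}$ is an \emph{$L$-defect} if $\len(1-z)\leq L$. It is a \emph{pure defect} if $1-z$ is the indicator of a tileable set. Two defects on $G^k$ are \emph{disjoint} if their supports are disjoint.
\end{definition}

\begin{lemma}\label{lem:prod}
If $z$ is an $L$-defect on $G^k$ and $z'$ is an $L'$-defect on $G^{k'}$, then $z(x)z'(y)$ is an $(L+L')$-defect on $G^k\times G^{k'}$. It is pure if $z$ and $z'$ are pure.
\end{lemma}

\begin{IEEEproof}
Apply Lemma~\ref{lem:basic}(a) to the two terms in $1-z(x)z'(y)=(1-z(x))+z(x)(1-z'(y))$. For pure defects, these terms are the indicators of disjoint tileable sets.
\end{IEEEproof}

We now fix the packings from which everything will be built. Let $m$ be the integer such that
\begin{equation}\label{eq:m}
t^2\leq m<2t^2\qquad\text{and}\qquad m+1\text{ is a power of }2.
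\end{equation}
For each $x\in G$, there are at most $t^2-t$ elements $x'\neq x$ for which $x'+T$ meets $x+T$. Greedy coloring therefore gives a map $\kappa:G\to\Z_m$ with $\kappa(x)\neq\kappa(x')$ for all such pairs. We call $\kappa(x)$ the \emph{color} of the translate $x+T$, and define
\[
P_c\eqdef\bigcup_{\kappa(x)=c}(x+T),\qquad \tau(y)\eqdef\{c\in\Z_m\mid y\in P_c\}.
\]
Each $P_c$ is tileable. The elements $y-a$, $a\in T$, receive distinct colors, so $|\tau(y)|=t$ for every $y\in G$.

\begin{lemma}\label{lem:start}
We have $\delta(t^5)\leq2$.
\end{lemma}

\begin{IEEEproof}
Let $f(x)$ be the left-hand side of~\eqref{eq:adm}, so that $f=1+tv$ with $v:G\to[0,t-1]$. For $c\in\Z_m$ and $j\in[1,t-1]$, the union of the translates $x+T$ with $\kappa(x)=c$ and $u(x)\geq j$ is tileable. The indicators of these sets add up to $f$, so $\len(f)\leq mt$. For $(x,y)\in G^2$ we have
\[
1=f(x)-v(x)\sum_{c\in\Z_m}\One_{P_c}(y).
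\]
By Lemma~\ref{lem:basic}(a), each of the two terms has length at most $mt$. Finally, $2mt\leq4t^3\leq t^5$.
\end{IEEEproof}

\section{Tilings from Signed Tilings and Disjoint Defects}\label{sec:comb}

This section contains two constructions, each taking a signed tiling and a pair of disjoint defects as input. In both, the sets of the signed tiling are placed over disjoint parts of an auxiliary space, so that they no longer overlap, and positive and negative terms are then cancelled inside that space. The general plan of moving holes through additional coordinates goes back to~\cite{GLT}. What matters here is that $M$ terms require only $O(\log M)$ copies of the space that carries the defects.

The first construction replaces a signed tiling by one that may be much shorter.

\begin{proposition}\label{prop:short}
Let $M=2^\mu$, $\mu\geq1$, with $\delta(M)$ finite. If there are two disjoint $L$-defects on $G^\Delta$, then
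\[
\delta\bigl(3(\mu+1)L+2\bigr)\leq\delta(M)+2(\mu+1)\Delta.
\]
\end{proposition}

\begin{IEEEproof}
Let $R\eqdef(G^\Delta)^{\mu+1}$ and $L'\eqdef(\mu+1)L$. Choose one of the two defects in each factor of $R$, and multiply. By Lemma~\ref{lem:prod}, the $2^{\mu+1}\geq M+1$ products are $L'$-defects, and they are pairwise disjoint. Denote $M+1$ of them by $z_0,z_1,\dots,z_M$.

Write $1=\sum_{i=1}^M(\One_{A_i}-\One_{B_i})$ on $X\eqdef G^{\delta(M)}$, with $A_i,B_i$ tileable. For $x\in X$, let
\begin{equation}\label{eq:IJ}
I(x)\eqdef\{i\mid x\in A_i\},\qquad J(x)\eqdef\{j\mid x\in B_j\}.
\end{equation}
Then $|I(x)|=|J(x)|+1$, and we fix a bijection $\pi_x:I(x)\to J(x)\cup\{0\}$. Define four functions of $(x,v,w)\in X\times R\times R$:
\begin{align*}
F_1&\eqdef\sum_{i\in I(x)}z_i(v), & F_3&\eqdef\sum_{i\in I(x)}z_i(v)\bigl(1-z_{\pi_x(i)}(w)\bigr),\\
F_2&\eqdef\sum_{j\in J(x)}z_j(w), & F_4&\eqdef\sum_{i\in I(x)}\bigl(1-z_i(v)\bigr)z_{\pi_x(i)}(w).
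\end{align*}
We have $F_3-F_4=F_1-F_2-z_0(w)$, and so
\begin{equation}\label{eq:five}
1=(1-z_0(w))+F_1-F_2-F_3+F_4.
\end{equation}

At any point of $R$, at most one of the $z_i$ is non-zero. Thus, for fixed $(v,w)$, the function $F_1$ is $0$ or $\pm\One_{A_i}(x)$ for one $i$, and $F_2$ is $0$ or $\pm\One_{B_j}(x)$ for one $j$. For fixed $(x,v)$, the function $F_3$ is $0$ or $\pm(1-z_j(w))$ for one $j$. For fixed $(x,w)$, since $\pi_x$ is injective, $F_4$ is $0$ or $\pm(1-z_i(v))$ for one $i$. By Lemma~\ref{lem:basic}(a), the five terms in~\eqref{eq:five} have lengths at most $L',1,1,L',L'$, respectively.
\end{IEEEproof}

The second construction removes the signs. It rests on a domino tiling of a box with deleted cells. Matchings of this kind are studied in~\cite{AAL}; we prove the simple case that we need.

\begin{lemma}\label{lem:box}
Let $S\geq2M+1$ be odd, and let $I,J\subseteq[1,M]$ satisfy $|I|=|J|+1$. Delete from the box $[0,S-1]^2\times[0,2]$ the cells $(2i,0,0)$, $i\in I$, and $(0,2j,1)$, $j\in J$. Then the remaining cells can be partitioned into pairs of adjacent cells.
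\end{lemma}

\begin{IEEEproof}
We refer to the last coordinate as the layer. Layer $2$ has an odd number of cells, and is traversed by a snake path starting at $(0,0,2)$. Pair $(0,0,2)$ with $(0,0,1)$, and pair the other cells of this path consecutively.

Write $I=\{i_0<\dots<i_p\}$ and $J\cup\{0\}=\{j_0<\dots<j_p\}$. In the square $[0,S-1]^2$, let $\gamma_s$ be the path that runs straight from $(0,2j_s)$ to $(2i_s,2j_s)$, and then straight to $(2i_s,0)$. It has an odd number of vertices. The paths are pairwise disjoint, because $\gamma_s$ lies in $[0,2i_s]\times[0,2j_s]$ and every later path avoids this rectangle.

The unavailable cells of layers $0$ and $1$ are exactly the first cell of each path in layer $1$, and the last cell of each path in layer $0$. Hence, in each of these layers, what remains of $\gamma_s$ is a path with an even number of cells, which we pair consecutively. Over each point of the square that lies on no path, we pair the cell of layer $0$ with the cell of layer $1$.
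\end{IEEEproof}

\begin{proposition}\label{prop:finish}
Let $M=2^\mu$, $\mu\geq1$, with $\delta(M)$ finite. If there are two disjoint pure defects on $G^\Delta$, then $G^d$ is tileable for $d=\delta(M)+(2\mu+3)\Delta$.
\end{proposition}

\begin{IEEEproof}
Call an ordered partition of a power of $G$, with empty parts allowed, a \emph{chain} if the union of any two consecutive parts is tileable. Let $Y_0,Y_1$ be the supports of the two defects, and let $W\eqdef G^\Delta\setminus(Y_0\cup Y_1)$. The complements of $Y_0$ and $Y_1$ are tileable, so $(Y_0,W,Y_1)$ is a chain. By Lemma~\ref{lem:basic}(a), the products of the parts of two chains, listed in snake order, again form a chain. Thus $(G^\Delta)^{\mu+1}$ has a chain with $S\eqdef3^{\mu+1}\geq2M+1$ parts.

Take the product of two such chains and the chain $(Y_0,W,Y_1)$. This partitions $R\eqdef(G^\Delta)^{2\mu+3}$ into sets $R_\xi$, indexed by the cells $\xi\in[0,S-1]^2\times[0,2]$, such that $R_\xi\cup R_{\xi'}$ is tileable whenever $\xi$ and $\xi'$ are adjacent.

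Write $1=\sum_{i=1}^M(\One_{A_i}-\One_{B_i})$ on $X\eqdef G^{\delta(M)}$, with $A_i,B_i$ tileable. The sets
\[
A_i\times R_{(2i,0,0)}\quad\text{and}\quad B_j\times R_{(0,2j,1)},\qquad i,j\in[1,M],
\]
are tileable and pairwise disjoint. Consider the complement of their union in $X\times R$. Its section at $x\in X$ is the union of the sets $R_\xi$ over the cells that remain in Lemma~\ref{lem:box}, for $I=I(x)$ and $J=J(x)$ as in~\eqref{eq:IJ}. By that lemma each section is tileable, and hence so is the complement.
\end{IEEEproof}

\section{Disjoint Defects from Finite Fields}\label{sec:field}

We now construct the defects required in Section~\ref{sec:comb}. With $m$ as in~\eqref{eq:m}, set
\[
q\eqdef(m+1)^{12}.
\]
Then $q$ is a power of $2$, $m$ divides $q-1$, and $\log_2q\leq36\log_2t$. Fix a primitive element $\theta$ of $\F_q$. Define $\ind:\F_q\to\Z_m$ by $\ind(\theta^a)\eqdef a\bmod m$ and $\ind(0)\eqdef0$, so that $\ind$ records the cyclotomic class of order $m$. Multiplicative characters are extended by $\chi(0)=0$.

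\begin{lemma}[Weil bound, {\cite[Theorem~5.41]{LN}}]\label{lem:weil}
Let $\chi$ be a multiplicative character of $\F_q$ of order $m>1$. Let $f\in\F_q[x]$ be monic, of positive degree, and not an $m$th power of a polynomial. If $f$ has $e$ distinct roots in its splitting field, then $\bigl|\sum_{\alpha\in\F_q}\chi(f(\alpha))\bigr|\leq(e-1)\sqrt q$.
\end{lemma}

The following standard count is of the type used in~\cite{WS}. It can also be read as a statement of almost independence, as in~\cite{AGHP}.

\begin{lemma}\label{lem:classes}
Let $j\in[1,3]$, let $\beta_1,\dots,\beta_j\in\F_q$ be distinct, and let $c_1,\dots,c_j\in\Z_m$. The fraction of $\alpha\in\F_q$ with $\ind(\alpha+\beta_l)=c_l$ for all $l\in[1,j]$ lies between $0.99\,m^{-j}$ and $1.01\,m^{-j}$.
\end{lemma}

\begin{IEEEproof}
Let $\omega$ be a primitive complex $m$th root of unity, let $\chi$ be the character with $\chi(\theta)=\omega$, and put
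\[
\Theta(\alpha)\eqdef m^{-j}\sum_{\mathbf{i}\in[0,m-1]^j}\omega^{-(i_1c_1+\dots+i_jc_j)}\chi(f_{\mathbf{i}}(\alpha)),
\qquad f_{\mathbf{i}}(x)\eqdef\prod_{l=1}^j(x+\beta_l)^{i_l}.
\]
If no $\alpha+\beta_l$ vanishes, then $\Theta(\alpha)$ is the indicator of the required event. At each of the other $j$ elements, it differs from the indicator by at most $2$. In $\sum_\alpha\Theta(\alpha)$, the term $\mathbf{i}=\mathbf{0}$ contributes $qm^{-j}$, and Lemma~\ref{lem:weil} applies to every other term. The number of suitable $\alpha$ therefore differs from $qm^{-j}$ by at most $2\sqrt q+6\leq3\sqrt q$. Since $m+1\geq8$, the relative error is at most $3m^3/(m+1)^6\leq3/512<0.01$.
\end{IEEEproof}

We associate a defect with each field element. The parameter $r$ trades length for dimension: laying $r$ packings along each axis divides the number of axes by $r$.

\begin{proposition}\label{prop:field}
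Let $r\geq1$ be an integer with $r^2\leq t$. There are a positive integer $K\leq t/r$ and $r$-defects $z_\alpha$ on $G^K$, $\alpha\in\F_q$, such that for every $y\in G^K$,
\[
|\{\alpha\in\F_q\mid z_\alpha(y)=0\}|\geq q/40.
\]
If $r=1$, all these defects are pure.
\end{proposition}

\begin{IEEEproof}
Let $K\eqdef\lceil t/(4r)\rceil$. Since $t/r\geq\sqrt t>4/3$, we have $K\leq t/r$. Choose distinct elements $\beta_{i,s}\in\F_q$ for $(i,s)\in[1,K]\times[1,r]$. Given $\alpha$, define the colors
\[
c_{i,s}\eqdef\ind(\alpha+\beta_{i,s}).
\]
Call $v\in G$ \emph{$i$-crowded} if $c_{i,s}\in\tau(v)$ for at least three values of $s$. Let $A_{i,s}\subseteq P_{c_{i,s}}$ be the union of the translates of color $c_{i,s}$ that contain no $i$-crowded point. This set is tileable, and
\[
h_i\eqdef\sum_{s=1}^r\One_{A_{i,s}}
\]
takes values in $\{0,1,2\}$. For $y=(y_1,\dots,y_K)$, let $z_\alpha(y)\eqdef1-h_i(y_i)$, where $i$ is the least index with $h_i(y_i)>0$. If there is no such index, let $z_\alpha(y)\eqdef1$.

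For each $s$, apply Lemma~\ref{lem:basic}(b) with $A_i=A_{i,s}$ and with $U_i$ the support of $h_i$. The indicators of the resulting $r$ tileable sets add up to $1-z_\alpha$. Hence $z_\alpha$ is an $r$-defect, and it is pure when $r=1$.

Now fix $y$, and choose $\alpha$ uniformly at random. Let $E_{i,s}$ be the event that
\begin{enumerate}
\item[(i)] $c_{i,s}\in\tau(y_i)$;
\item[(ii)] $c_{i',s'}\notin\tau(y_{i'})$ for all $(i',s')\neq(i,s)$; and
\item[(iii)] the translate of color $c_{i,s}$ that contains $y_i$ has no $i$-crowded point.
\end{enumerate}
These $Kr$ events are pairwise disjoint. On $E_{i,s}$ we have $h_i(y_i)=1$ and $h_{i'}(y_{i'})=0$ for $i'\neq i$, and so $z_\alpha(y)=0$.

Put $\rho\eqdef t/m$, so that $1/(2t)<\rho\leq1/t$. By Lemma~\ref{lem:classes}, (i) holds with probability at least $0.99\rho$, and the probability that (i) holds while (ii) fails is at most $1.01(Kr-1)\rho^2$.

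Suppose that (i) holds while (iii) fails. There are $t$ choices for the color $c_{i,s}$, and then $t$ choices for a crowded point $v$ of the corresponding translate. There are $\binom{r-1}{2}$ choices for two further indices $s',s''$ whose colors lie in $\tau(v)$, and $t^2$ choices for those colors. By Lemma~\ref{lem:classes}, the probability of this case is at most $1.01\,t\binom{r-1}{2}\rho^3$.

Since $Kr\leq t/4+r$, we have
\[
(Kr-1)\rho+t\binom{r-1}{2}\rho^2\leq\frac14+\frac{r-1}{t}+\frac{(r-1)(r-2)}{2t}=\frac14+\frac{r(r-1)}{2t}\leq\frac34.
\]
Thus $\Pr(E_{i,s})\geq(0.99-1.01\cdot0.75)\rho\geq\rho/5$. As $Kr\geq t/4$, we conclude that $\Pr(z_\alpha(y)=0)\geq Kr\rho/5\geq1/40$.
\end{IEEEproof}

\subsection{Choosing the Field Elements}

Proposition~\ref{prop:field} does not yet provide two disjoint defects. To obtain them, we read a word from some auxiliary coordinates and let it select the field elements. For a given $y$, the words that make a bad selection will form a set so thin that a single packing of the auxiliary coordinates covers it.

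This is modeled on hat-guessing strategies for complete bipartite graphs, where wrong guesses on one side leave the other side with a short list~\cite{BHKL,ABST}. The link between binary trees and sequential guessing is familiar from Littlestone's work~\cite{Lit}, and part (a) of the next lemma is related to the condensers for Chor--Goldreich sources in~\cite{DMOZ}.

For integers $M\geq2$ and $\nu\geq1$, consider the set of words
\[
\cW\eqdef[1,M^\nu]\times[1,M^{\nu-1}]\times\dots\times[1,M].
\]
A \emph{binary tree} is a set of $2^\nu$ words obtained by starting from the empty prefix and, $\nu$ times, extending every current prefix by two distinct letters. The two letters may depend on the prefix.

\begin{lemma}\label{lem:tree}
With $\cW$ as above, the following hold.
\begin{enumerate}
\item[(a)] Let $\Omega$ be a set of size $2^\nu$. There is a map $g:\cW\to\Omega$ such that, for every $\Omega'\subseteq\Omega$ with $|\Omega'|\leq M^{-6}|\Omega|$, the set $g^{-1}(\Omega')$ contains no binary tree.
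\item[(b)] If $\cL\subseteq\cW$ contains no binary tree, then there is a rule $\sigma$, assigning a possible next letter to each proper prefix, such that every $w\in\cL$ satisfies $w_p=\sigma(w_1,\dots,w_{p-1})$ for some $p\in[1,\nu]$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
(a) A binary tree is specified by $2^p$ letters at each position $p$. Since $\sum_{p=1}^\nu(\nu+1-p)2^p\leq2^{\nu+1}\sum_{h\geq1}h2^{-h}=4\cdot2^\nu$, there are at most $M^{4\cdot2^\nu}$ binary trees. Choose $g$ uniformly at random. A given tree is mapped into a given $\Omega'$ with probability at most $M^{-6\cdot2^\nu}$, and there are at most $2^{2^\nu}$ sets $\Omega'$. The probability of failure is therefore at most $(2M^{-2})^{2^\nu}<1$.

(b) Call a full word \emph{rich} if it belongs to $\cL$. Recursively, call a proper prefix rich if at least two of its one-letter extensions are rich. The empty prefix is not rich, as otherwise $\cL$ would contain a binary tree. A proper prefix that is not rich has at most one rich extension. Let $\sigma$ choose the last letter of that extension when it exists, and define $\sigma$ arbitrarily in all other cases. For $w\in\cL$, let $p\geq1$ be the length of its shortest rich prefix. Then $w_p=\sigma(w_1,\dots,w_{p-1})$.
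\end{IEEEproof}

The alphabets decrease along the word for the following reason. Most nodes of a tree are near the leaves, so large alphabets at the beginning hardly affect the count in (a). On the other hand, a letter from a large alphabet will cost few coordinates.

\begin{proposition}\label{prop:pair}
Let $M=2^\mu$, $\mu\geq1$, with $\delta(M)$ finite, and let $r\geq1$ be an integer with $r^2\leq t$. Put $b\eqdef168\mu$ and $\nu\eqdef b\log_2q$. Then there are two disjoint $(br)$-defects on $G^\Delta$ for some
\begin{equation}\label{eq:Delta}
\Delta\leq\frac{bt}{r}+\sum_{h=1}^{\nu}\delta(M^h).
\end{equation}
If $r=1$, both defects can be taken to be pure.
\end{proposition}

\begin{IEEEproof}
Take $K$ and $z_\alpha$ from Proposition~\ref{prop:field}. Let $Y\eqdef(G^K)^b$ and $\Omega\eqdef\F_q^b$, so that $|\Omega|=2^\nu$. For $\boldsymbol{\alpha}=(\alpha_1,\dots,\alpha_b)\in\Omega$ and $y=(y^1,\dots,y^b)\in Y$, define
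\[
Z_{\boldsymbol{\alpha}}(y)\eqdef\prod_{l=1}^bz_{\alpha_l}(y^l).
\]
By Lemma~\ref{lem:prod}, this is a $(br)$-defect, which is pure if $r=1$. For every $y$, the set $\Omega_y\eqdef\{\boldsymbol{\alpha}\mid Z_{\boldsymbol{\alpha}}(y)\neq0\}$ satisfies
\begin{equation}\label{eq:sparse}
|\Omega_y|/|\Omega|\leq(39/40)^{168\mu}\leq\exp(-4.2\mu)\leq M^{-6}.
\end{equation}

For $p\in[1,\nu]$, let $M_p\eqdef M^{\nu+1-p}$ and $X_p\eqdef G^{\delta(M_p)}$. Cover $X_p$ by tileable sets $C_{p,1},\dots,C_{p,M_p}$, and for each $x_p\in X_p$ choose a letter $\lambda_p(x_p)$ with $x_p\in C_{p,\lambda_p(x_p)}$. Every point $x$ of $X\eqdef X_1\times\dots\times X_\nu$ then has a word $\lambda(x)\eqdef(\lambda_1(x_1),\dots,\lambda_\nu(x_\nu))\in\cW$. The space $X\times Y$ is $G^\Delta$ with $\Delta$ as in~\eqref{eq:Delta}.

Let $g$ be the map from Lemma~\ref{lem:tree}(a). Our first defect is
\[
z(x,y)\eqdef Z_{g(\lambda(x))}(y).
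\]
By Lemma~\ref{lem:basic}(a), it is a $(br)$-defect, which is pure if $r=1$.

By~\eqref{eq:sparse}, the set $\cL_y\eqdef g^{-1}(\Omega_y)$ contains no binary tree. Let $\sigma_y$ be the rule that Lemma~\ref{lem:tree}(b) gives for $\cL_y$, and define
\[
Q\eqdef\bigl\{(x,y)\bigm| x_p\in C_{p,\,\sigma_y(\lambda_1(x_1),\dots,\lambda_{p-1}(x_{p-1}))}\text{ for some }p\in[1,\nu]\bigr\}.
\]
For each $y$, the section of $Q$ is tileable by Lemma~\ref{lem:basic}(b). Hence $Q$ is tileable, and $z'\eqdef1-\One_Q$ is a pure defect.

Finally, suppose that $z(x,y)\neq0$. Then $\lambda(x)\in\cL_y$, so $\sigma_y$ predicts $\lambda_p(x_p)$ correctly for some $p$. Since $x_p\in C_{p,\lambda_p(x_p)}$, we get $(x,y)\in Q$ and $z'(x,y)=0$. Thus $z$ and $z'$ are disjoint.
\end{IEEEproof}

\section{Tilings in Linear Dimension}\label{sec:main}

We start from the signed tiling of Lemma~\ref{lem:start} and shorten it repeatedly, until its length is an absolute constant. The early rounds can afford a large value of $r$, and so they use few coordinates.

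\begin{lemma}\label{lem:rec}
There is an absolute integer constant $j_0\geq20$ such that $\delta(2^j)\leq2+t\,2^{-j/20}$ for every integer $j\geq j_0$.
\end{lemma}

\begin{IEEEproof}
We use downward induction on $j$. The value of $j_0$ is specified at the end, and no implied constant depends on it.

\textbf{Case 1:} $2^j\geq t^5$. Then $\delta(2^j)\leq2$ by Lemma~\ref{lem:start}.

\textbf{Case 2:} $2^j<t^5$, $j\geq j_0$, and the claim holds for all integers larger than $j$. Set
\[
\mu\eqdef2j,\qquad M\eqdef2^\mu,\qquad r\eqdef\lfloor2^{j/10}\rfloor,\qquad E\eqdef t\,2^{-j/10}.
\]
Since $2^{j/10}<\sqrt t$, we have $r^2\leq t$ and $E>\sqrt t$. Also $t/r\leq2E$. The induction hypothesis gives $\delta(M^h)\leq2+t\,2^{-jh/10}$ for all $h\geq1$, and in particular $\delta(M)\leq3E$.

Apply Proposition~\ref{prop:pair}. Here $b=336j$ and $\nu=O(j\log t)=O(jE)$. We obtain two disjoint $(336jr)$-defects on $G^\Delta$, where
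\[
\Delta\leq672jE+2\nu+t\sum_{h\geq1}2^{-jh/10}\leq672jE+2\nu+2E=O(jE).
\]
Proposition~\ref{prop:short} now yields
\[
\delta\bigl(1008j(2j+1)r+2\bigr)\leq3E+2(2j+1)\Delta\leq c\,j^2\,t\,2^{-j/10}
\]
for an absolute constant $c$. Choose $j_0\geq20$ so that all $j\geq j_0$ satisfy
\[
1008j(2j+1)2^{j/10}+2\leq2^j\qquad\text{and}\qquad c\,j^2\leq2^{j/20}.
\]
Since $\delta$ is non-increasing, it follows that $\delta(2^j)\leq t\,2^{-j/20}$.
\end{IEEEproof}

\begin{theorem}\label{th:group}
There is an absolute constant $C\geq1$ with the following property. If $T$ is an admissible subset of size $t$ of a finite Abelian group $G$, then $G^d$ is tileable by $T$ for some $d\leq Ct$.
\end{theorem}

\begin{IEEEproof}
Apply Proposition~\ref{prop:pair} with $\mu=j_0$ and $r=1$, so that $\nu=O(\log t)$. By Lemma~\ref{lem:rec}, we obtain two disjoint pure defects on $G^\Delta$, where
\[
\Delta\leq168j_0t+2\nu+t\sum_{h\geq1}2^{-j_0h/20}=O(t).
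\]
By Proposition~\ref{prop:finish}, $G^d$ is tileable for $d=\delta(2^{j_0})+(2j_0+3)\Delta=O(t)$.
\end{IEEEproof}

We return to the integer grid. A tiling of $\Z^d$ is \emph{periodic} if it is invariant under a subgroup of finite index.

\begin{theorem}\label{th:grid}
Let $T\subset\Z^n$ be a tile with $t$ points, whose affine span has dimension $k\leq\min\{n,t-1\}$. Then $T$ tiles $\Z^d$ for some $d\leq n+k(Ct-1)$. The tiling is periodic, and every copy is obtained from $T\times\{0\}^{d-n}$ by a permutation of the coordinates and a translation.
\end{theorem}

\begin{IEEEproof}
We may assume that $t\geq2$ and $0\in T$. Let $H$ be the subgroup of $\Z^n$ generated by $T$, which has rank $k$. Take $\phi$ from Lemma~\ref{lem:adm}, apply Theorem~\ref{th:group} to $\phi(T)$, and apply Lemma~\ref{lem:lift} to the restriction of $\phi$ to $H$. For some $e\leq Ct$, this gives a tiling of $H^e$ by axis copies of $T$, invariant under a subgroup of finite index.

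There are $k$ coordinates of $\Z^n$ such that the projection onto them is injective on $H$. Write $x=(x',x'')\in\Z^{n-k}\times\Z^k$, where $x''$ consists of these coordinates. Put $d\eqdef n+k(e-1)$, and define
\[
\iota:H^e\to\Z^d,\qquad\iota(x_1,\dots,x_e)\eqdef(x_1'+\dots+x_e',\,x_1'',\dots,x_e'').
\]
This homomorphism is injective, and each $\iota(T^{(i)})$ is obtained from $T\times\{0\}^{d-n}$ by permuting the coordinates. Hence the subgroup $\iota(H^e)$ is tiled by copies of the required form. Choose a subgroup $\Lambda$ of $\Z^d$ that meets $\iota(H^e)$ trivially, and for which $\iota(H^e)+\Lambda$ has finite index. Translating the tiling by $\Lambda$, and then by representatives of the cosets of $\iota(H^e)+\Lambda$, gives a periodic tiling of $\Z^d$.
\end{IEEEproof}

The lower bound in our last theorem comes from the example in~\cite{GLT}, slightly modified. We include the count for completeness.

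\begin{theorem}\label{th:order}
For every $t\geq1$,
\[
\frac{t-2}{9}\leq D(t)\leq Ct.
\]
\end{theorem}

\begin{IEEEproof}
A set that tiles $\Z^d$ also tiles $\Z^{d+1}$, so the upper bound is the case $n=1$ of Theorem~\ref{th:grid}.

For the lower bound we may assume that $t\geq6$. Let $k\eqdef\lfloor t/3\rfloor$ and
\[
T\eqdef[0,k-1]\cup\{k,2k,\dots,k^2-k\}\cup[k^2-k+1,k^2].
\]
Then $|T|=3k-1\leq t$. The set $T$ is symmetric and contains two points at distance $1$, so every isometric copy of it in $\Z^d$ is an axis copy. Every integer in $[1,k^2]$ has the form $jk-i$ with $j\in[1,k]$ and $i\in[0,k-1]$, and is thus a difference of two elements of $T$. Disjoint copies on the same line are therefore offset by more than $k^2$.

Suppose that $T$ tiles $\Z^d$. The cube $[1,R]^d$ is met by $dR^{d-1}$ axis-parallel lines, and each of them carries at most $R/k^2+2$ copies that meet the cube. Hence $R^d\leq dR^{d-1}(R/k^2+2)\cdot3k$. Letting $R\to\infty$ gives $d\geq k/3\geq(t-2)/9$.
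\end{IEEEproof}

\section{Discussion}\label{sec:disc}

We have shown that the dimension needed to tile with a set of $t$ integers is at most linear in $t$, whatever the distances between its elements, and that some sets require linear dimension. The known bounds are collected in Table~\ref{tab:summary}.

\begin{table}[ht]
\centering
\caption{Dimensions $d$ for which $T$ tiles $\Z^d$}
\label{tab:summary}
{\renewcommand{\arraystretch}{1.2}
\begin{tabular}{llll}
\hline\hline
Tile & Dimension & Source & Comments\\
\hline
$T\subseteq[1,k]^n$ & $\exp(O((n\log k)^2))$ & \cite{GLT} & depends on the diameter\\
$[-k,k]\setminus\{0\}$ & $4$, improved to $3$ & \cite{Met}, \cite{Cam} & one family of tiles\\
$T\subset\Z$, $|T|=t$ & $O(t)$ & Theorem~\ref{th:order} & optimal up to a constant\\
$T\subset\Z^n$, $|T|=t$ & $n+O(t\min\{n,t\})$ & Theorem~\ref{th:grid} & \\
\hline\hline
\end{tabular}}
\end{table}

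The finite field contributes two properties to the proof. The classes of any three shifts of $\alpha$ are nearly independent, which gives Proposition~\ref{prop:field}. In addition, the number of choices for $\alpha$ is polynomial in $t$, which keeps the words in Proposition~\ref{prop:pair} short. Any family of color assignments with these two properties would also serve. We end with two directions that remain open.

\subsection{The Constant}

We did not optimize $C$, and the value given by the proof is very large. It is natural to ask whether $D(t)/t$ converges, and whether the density of packings on a line, which gives our lower bound, is asymptotically the only obstruction. We also do not know whether the factor $k$ in Theorem~\ref{th:grid} is necessary.

\subsection{Tiles with Few Gaps}

Cambie~\cite{Cam} asked whether the dimension can be bounded in terms of the number of gaps of $T\subset\Z$, which would strengthen the conjecture proved here. The constructions of Section~\ref{sec:comb} do not involve $|T|$. However, the signed tiling of Lemma~\ref{lem:start} uses all the translates of $T$, and its length grows with $|T|$ even if there is a single gap. A different initial signed tiling would be needed to approach this question by our method.

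\begin{thebibliography}{99}

\bibitem{GLT}
V.~Gruslys, I.~Leader, and T.~S. Tan, ``Tiling with arbitrary tiles,'' \emph{Proc. London Math. Soc.}, vol.~112, pp.~1019--1039, 2016.

\bibitem{GLTomon}
V.~Gruslys, I.~Leader, and I.~Tomon, ``Partitioning the Boolean lattice into copies of a poset,'' \emph{J. Combin. Theory Ser. A}, vol.~161, pp.~81--98, 2019.

\bibitem{Met}
H.~Metrebian, ``Tiling with punctured intervals,'' \emph{Mathematika}, vol.~65, 2019.

\bibitem{Cam}
S.~Cambie, ``Punctured intervals tile $\Z^3$,'' arXiv preprint, 2018.

\bibitem{WS}
H.~Wei and M.~Schwartz, ``Perfect codes correcting a single burst of limited-magnitude errors,'' arXiv preprint, Jan. 2022.

\bibitem{AMOT}
K.~A.~S. Abdel-Ghaffar, R.~J. McEliece, A.~M. Odlyzko, and H.~C.~A. van Tilborg, ``On the existence of optimum cyclic burst-correcting codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~32, pp.~768--775, 1986.

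\bibitem{YCFG}
Z.~Yuan, T.~Chen, R.~Feng, and G.~Ge, ``New results on limited magnitude error correcting codes,'' arXiv:2607.05026, 2026.

\bibitem{BE}
S.~Buzaglo and T.~Etzion, ``Tilings with $n$-dimensional chairs and their applications to asymmetric codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~59, pp.~1573--1582, 2013.

\bibitem{SS}
S.~Stein and S.~Szab\'o, \emph{Algebra and Tiling}. Mathematical Association of America, 1994.

\bibitem{AAL}
R.~E.~L. Aldred, R.~P. Anstee, and S.~C. Locke, ``Perfect matchings after vertex deletions,'' \emph{Discrete Math.}, vol.~307, 2007.

\bibitem{LN}
R.~Lidl and H.~Niederreiter, \emph{Finite Fields}, 2nd~ed. Cambridge University Press, 1997.

\bibitem{AGHP}
N.~Alon, O.~Goldreich, J.~H{\aa}stad, and R.~Peralta, ``Simple constructions of almost $k$-wise independent random variables,'' \emph{Random Structures Algorithms}, vol.~3, pp.~289--304, 1992.

\bibitem{BHKL}
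S.~Butler, M.~T. Hajiaghayi, R.~D. Kleinberg, and T.~Leighton, ``Hat guessing games,'' \emph{SIAM J. Discrete Math.}, vol.~22, pp.~592--605, 2008.

\bibitem{ABST}
N.~Alon, O.~Ben-Eliezer, C.~Shangguan, and I.~Tamo, ``The hat guessing number of graphs,'' \emph{J. Combin. Theory Ser. B}, vol.~144, pp.~119--149, 2020.

\bibitem{Lit}
N.~Littlestone, ``Learning quickly when irrelevant attributes abound: A new linear-threshold algorithm,'' \emph{Machine Learning}, vol.~2, pp.~285--318, 1988.

\bibitem{DMOZ}
D.~Doron, D.~Moshkovitz, J.~Oh, and D.~Zuckerman, ``Almost Chor--Goldreich sources and adversarial random walks,'' in \emph{Proc. 55th ACM Symp. Theory of Computing (STOC)}, 2023.

\end{thebibliography}

\end{document}
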